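\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Exa}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Singularities of Affine Schubert Varieties]{Smooth Points and Generic Singularities of Affine Schubert Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the singularities of an arbitrary Schubert variety $X_w$ in the affine flag variety of $SL_n$. We show that smoothness at a torus-fixed point is decided by counting rectangles in a diagram, and we describe the singular locus in terms of the finite patterns in $w$. Our main theorem classifies the singularities at the generic points of the singular locus. There are exactly five families. Two are the ones found by Cortez and Manivel in the finite flag manifold. The others are the Kleinian singularities of type $A$, the cones over smooth hyperplane sections of $\PP^{a-1}\times\PP^{b-1}$, and the cones over the product of $\PP^1$ with an even-dimensional quadric.
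\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation from the finite flag manifold}

One can ask three basic questions about the singularities of a Schubert variety. Is a given fixed point smooth? What is the singular locus? What does the variety look like along each component of that locus?

For $GL_n/B$ all three have been answered. Lakshmibai and Seshadri \cite{LSe} computed the tangent spaces. The singular locus, conjectured by Lakshmibai and Sandhya \cite{LSa}, was determined in \cite{BW,Co,KLR,Ma1}. Cortez \cite{Co} and Manivel \cite{Ma2} showed that every generic singularity is a cone of rank one matrices or a quadric cone.

Much less is known in the affine flag variety. The Schubert varieties which are smooth or rationally smooth everywhere were classified in \cite{BC,RS}. For spherical Schubert varieties in the affine Grassmannian, the generic singularities are Kleinian or minimal nilpotent \cite{KP,MOV}. Kuttler and Lakshmibai \cite{KL} studied the other Schubert varieties of the affine Grassmannian and pointed out the role of imaginary tangent vectors. Boe and Graham \cite{BG}, completing work of Graham and Li, found all the singular loci for $n=3$. They note that nothing comparable was known for any other infinite-dimensional flag variety, apart from the case $n=2$. For recent work on the related question of rational smoothness, see Gaetz and Gao \cite{GG}.

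Our starting point is the paper of Fluegemann \cite{Fl}. It gives a diagrammatic smoothness test for positroid varieties and for Schubert varieties at $321$-avoiding points, and it raises the question of what happens in the affine case. It also shrinks singular pairs to minimal ones by deletion and contraction, that is, by taking fixed loci of circles. We use fixed loci in the same spirit to answer the three questions above for every $n$. We treat the finite-dimensional Schubert varieties, and not the opposite ones of finite codimension.

\subsection{The Results}

We work over $\C$. Let $W$ be the group of bijections $x:\Z\to\Z$ with $x(i+n)=x(i)+n$ and $\sum_{i=1}^n(x(i)-i)=0$. We draw $x$ as the set of \textbf{dots} $(i,x(i))$ in the plane, and we call such a dot simply $i$. A \textbf{translate} of a figure is its shift by a multiple of $(n,n)$. The translates of a dot form a \textbf{strand}.

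The \textbf{box} $(p,q)$ is the unit square $[p,p+1]\times[q,q+1]$. Let $r_x(p,q)$ be the number of dots northwest of it. Then $x\le w$ in Bruhat order if and only if $r_x\le r_w$ \cite[Section 8.3]{BjB}.

\begin{Def}
Fix $x\le w$ and put $d=r_w-r_x$. As in \cite{BW}, a box is \textbf{shaded} if $d>0$ there. Write $i\prec j$ if $i<j$ and $x(i)<x(j)$, and in that case put $R_{ij}=[i,j]\times[x(i),x(j)]$. The pair $(i,j)$ is an \textbf{arrow} if every box of $R_{ij}$ is shaded. The two dots may lie on the same strand.
\end{Def}

\begin{Thm}[Smoothness Theorem]\label{thm:smooth}
The variety $X_w$ is smooth at $x$ if and only if the number of arrows, up to translation, equals $\ell(w)-\ell(x)$.
\end{Thm}

Near $x$, the variety $X_w$ is the product of an affine space and a \textbf{slice} $N_{x,w}$ of dimension $\ell(w)-\ell(x)$. We call $x$ a \textbf{maximal singular point} if $X_x$ is an irreducible component of the singular locus of $X_w$. Let $Q^{m}$ denote a smooth projective quadric of dimension $m$.

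\begin{Thm}[Main Theorem]\label{thm:main}
If $x$ is a maximal singular point of $X_w$, then $N_{x,w}$ is isomorphic to one of the following:
\begin{enumerate}
\item the Kleinian surface $uv=h^k$, with $k\ge2$;
\item the cone over $\PP^{a-1}\times\PP^{b-1}$, with $2\le a\le b$;
\item the cone over $Q^{2k-2}$, with $k\ge3$;
\item the cone over $\{p_1q_1+\dots+p_aq_a=0\}\subset\PP^{a-1}\times\PP^{b-1}$, with $2\le a\le b$ and $b\ge3$;
\item the cone over $\PP^1\times Q^{2k-2}$, with $k\ge2$.
\end{enumerate}
Products are taken in their Segre embeddings. Every variety on this list occurs for some $n$.
\end{Thm}

The same list covers the affine Grassmannian and the other partial affine flag varieties of $SL_n$, by pulling back to the full one.

For the cone over a smooth projective variety, the multiplicity is the degree and the local intersection cohomology is the primitive cohomology. So we obtain the multiplicity and the Kazhdan--Lusztig polynomial at every maximal singular point:
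\[
\begin{array}{c|c|c|c}
\text{type}&\ell(w)-\ell(x)&\text{multiplicity}&P_{x,w}(q)\\ \hline
(1)&2&2&1\\
(2)&a+b-1&\binom{a+b-2}{a-1}&1+q+\dots+q^{a-1}\\
(3)&2k-1&2&1+q^{k-1}\\
(4)&a+b-2&\binom{a+b-2}{a-1}&1+q+\dots+q^{\min(a,b-1)-1}\\
(5)&2k&4k-2&1+q+q^{k-1}
\end{array}
\]
The last column measures how far rational smoothness is from smoothness.

\begin{Cor}
If $X_w$ is rationally smooth at $x$, then every component of the singular locus through $x$ has codimension two and is of Kleinian type.
\end{Cor}

\begin{Exa}
For $n=4$ take $x=[2,1,4,3]$ and $w=[4,-1,6,1]$ in window notation. The slice consists of the pairs of singular $2\times2$ matrices whose products in both orders vanish (see Subsection \ref{sub:exist}). This is the cone over $\PP^1\times\PP^1\times\PP^1$. It has multiplicity $6$, and $P_{x,w}=1+2q$.
\end{Exa}

Finally, we read the singular locus from $w$. For a finite interval $I\subset\Z$, let $w_I\in S_{|I|}$ be the pattern of $w$ on $I$. For $v\le w_I$, let $w[v]:\Z\to\Z$ be obtained from $w$ by rearranging its values on $I$ into the pattern $v$. This bijection is usually not periodic, but $r_{w[v]}$ still makes sense.

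\begin{Thm}\label{thm:locus}
The variety $X_w$ is singular at $x$ if and only if $r_x\le r_{w[v]}$ for some finite interval $I$ and some maximal singular point $v$ of the finite Schubert variety $X_{w_I}$.
\end{Thm}

The permutations $v$ are listed explicitly in \cite{BW,Co,KLR,Ma1}. Thus Theorem \ref{thm:locus} writes the singular locus as a union of explicit rank loci, though we do not claim that these loci are irreducible. At $x=e$ it recovers the theorem of \cite{RS} that $X_w$ is smooth exactly when $w$ avoids $3412$ and $4231$.

Several of our tools are borrowed. Fixed loci of subtori are related to patterns in \cite{BB}. The finite map defined by the invariant curves is from \cite{Br}. Tangent spaces along invariant curves, and their relation to rank two, are studied in \cite{CK,Dy}. The comparison of weights at adjacent vertices of a graph is familiar from GKM theory \cite{GZ}.

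\section{Background Information}

\subsection{Slices}

Give $\C((t))^n$ a topological basis $e_j$, $j\in\Z$, with $te_j=e_{j-n}$. Let $E_q$ be the closed span of the $e_j$ with $j\le q$. Then $X_w$ is the set of periodic lattice flags $(V_p)$ satisfying $\dim V_p/(V_p\cap E_q)\le r_w(p,q)$ for all $p,q$.

Fix $x\le w$. The slice $N=N_{x,w}$ is the intersection of $X_w$ with the opposite cell of $x$. It is a normal irreducible affine variety of dimension $D=\ell(w)-\ell(x)$, and it meets the cell of $y$ exactly when $x\le y\le w$. For these facts and for the invariant curves below, see \cite[Chapters 7, 8 and 12]{Ku}. We write $0$ for the point $x\in N$. Then $x$ is a maximal singular point exactly when $0$ is an isolated singularity of $N$.

A flag in the opposite cell has $V_p$ spanned by the vectors $\sum_j z_{ij}e_{x(j)}$ with $i\le p$. Here $Z=(z_{ij})$ satisfies $z_{i+n,j+n}=z_{ij}$ and $z_{ii}=1$, and its other entries vanish unless $i\prec j$. It has determinant $1$ as an $n\times n$ matrix over $\C[t^{-1}]$.

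Given a box $b$, use the dots northwest of $b$ as pivots. The rank condition at $b$ becomes
\begin{equation}\label{eq:rank}
\rank Z^b\le d(b),\qquad Z^b_{ij}=\sum(-1)^m z_{ik_1}z_{k_1k_2}\cdots z_{k_mj}.
\end{equation}
The rows $i$ of $Z^b$ are the dots southwest of $b$, and the columns $j$ are the dots northeast of $b$. The sum is over all chains $i\prec k_1\prec\dots\prec k_m\prec j$, with $m\ge0$, whose intermediate dots lie northwest of $b$.

The maximal torus $T$, including loop rotation, acts on $N$. The coordinate $z_{ij}$ has weight $\ep_i-\ep_j$, where $\ep_i-\ep_{i+n}=\delta$ for all $i$. Modulo $\delta$, the symbol $\ep_i$ depends only on the strand of $i$. The \textbf{width} $j-i$ and the \textbf{height} $x(j)-x(i)$ are linear functions of the weight, and both are positive on every coordinate.

Let $i\prec j$ lie on different strands, and let $t_{ij}\in W$ be the corresponding reflection. Then $r_{xt_{ij}}-r_x$ is the sum of the indicator functions of the translates of $R_{ij}$. If $xt_{ij}\le w$, we call $(i,j)$ an \textbf{edge}. We take edges up to translation and identify them with their weights. The $T$-stable curves in $N$ are exactly the coordinate axes of the edges.

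The common zero locus of the edge coordinates contains no such curve, so it is $\{0\}$. Therefore
\begin{equation}\label{eq:finite}
\C[N]\text{ is finite over the subring generated by the edge coordinates.}
\end{equation}
In particular, all weights of $\C[N]$ lie in the cone spanned by the edges.

We call $R_{i,i+n}$ the \textbf{square} of the strand of $i$. A pair $i\prec j$ is \textbf{thin} if its width or its height is less than $n$. Every edge is an arrow. Every thin arrow is an edge, because the translates of its rectangle do not overlap. The rectangle of any other arrow contains a square.

We also need one inequality. Suppose the box $(p,q)$ is strictly northwest of $(p',q')$. Say that a dot is \textbf{between} them if it is southeast of the first and northwest of the second. Counting the dots of $w$ and of $x$ in that region gives
\begin{equation}\label{eq:ineq}
d(p,q)+d(p',q')\ \ge\ d(p,q')+d(p',q)-\#\{\text{dots of $x$ between the two boxes}\}.
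\end{equation}

\subsection{Fixed Loci}

Let $U$ be a real vector space spanned by weights of coordinates. Let $N^U\subset N$ be the locus where all coordinates with weight outside $U$ vanish. It is the fixed locus of a subtorus, so it is smooth wherever $N$ is smooth.

Let $W_U$ be generated by the $t_{ij}$ with $\ep_i-\ep_j\in U$. This is a product of finite and affine symmetric groups. The flags fixed by the subtorus split into direct sums, and the component through $x$ is the flag variety of $W_U$. Schubert cells meet this component in Schubert cells, as in \cite{BB}. Hence \emph{every irreducible component of $N^U$ is a slice for $W_U$}. The components correspond to the maximal elements of $xW_U\cap[e,w]$ above $x$, where the coset carries the Bruhat order of $W_U$.

If all edges lie in $U$, then $N=N^U$ by \eqref{eq:finite}, and so $w\in xW_U$.

\subsection{Rank Two}

For $n=2$ we may shift indices so that $x=[1+k,2-k]$, where $k=\ell(x)$. Put $x^+=[3+k,-k]$. When $k\ge1$, this is the element of length $k+2$ with the same descents as $x$.

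\begin{Lem}\label{lem:two}
Let $n=2$.
\begin{enumerate}
\item[(a)] Let $k\ge1$ and $w=x^+$. There are two edges $\beta,\beta^*$, with $\beta+\beta^*=(k+1)\delta$. The slice is the surface $z_\beta z_{\beta^*}=\pm h^{k+1}$, where $h=z_{13}=-z_{24}$. Both squares are shaded, and so is every box with a dot to its northwest and a dot to its southeast.
\item[(b)] All other slices of dimension at most two are smooth. A slice of dimension at least three has non-isolated singularities.
\item[(c)] If both squares are shaded, then $N$ is singular.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) The box $(2,k+3)$ is unshaded and has no dot to its northwest. By \eqref{eq:rank}, the only entries left off the diagonal are $h=z_{13}$, $z_\beta=z_{1,2k+2}$, $z_{\beta^*}=z_{23}$, and $z_{2,2+2a}$ for $1\le a\le k$. With $\tau=t^{-1}$, the determinant condition is
\[
(1+h\tau)(1+z_{24}\tau+\dots+z_{2,2+2k}\tau^k)-z_\beta z_{\beta^*}\tau^{k+1}=1,
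\]
which defines the stated surface. Passing from $x$ to $x^+$ raises the first strand by $2$ and lowers the second by $2$. So $d=1$ on each box having no dot of the first strand to its southeast and no dot of the second strand to its northwest. This includes the boxes listed.

(b) Singularities are unchanged when $x$ is multiplied by a descent of $w$ on the corresponding side. In the remaining cases of dimension two, two such moves take $x$ to $w$. Slices of smaller dimension are smooth because they are normal. In dimension at least three, the point given by (a) for $w$ lies strictly above $x$.

(c) The box $(1,k+2)$ lies in the first square, and it is shaded only if $w\ge x^+$. This settles the case $k\ge1$. For $k=0$ we use both squares. Then $w$ lies above both elements of length two, and (b) applies.
\end{proof}

\begin{Def}
The slice $N$ is \textbf{tame} if $N\setminus\{0\}$ is smooth. Let $\beta,\gamma$ be distinct edges of a tame slice, spanning a plane $\Pi$. They are \textbf{joined}, written $\beta\sim\gamma$, if $N^\Pi$ is irreducible. Otherwise they are \textbf{split}, written $\beta\not\sim\gamma$. They are \textbf{partners} if $N^\Pi$ is a surface as in Lemma \ref{lem:two}(a).
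\end{Def}

\begin{Lem}\label{lem:planes}
Let $N$ be tame.
\begin{enumerate}
\item[(a)] For a split pair, $N^\Pi$ is the union of the two axes. For a joined pair which are not partners, $N^\Pi$ is an affine space whose coordinates are the edge coordinates with weight in $\Pi$.
\item[(b)] Every edge is thin. There is at most one edge from a given strand to another.
\item[(c)] Two edges with a common source, or with a common target, are joined.
\item[(d)] Let $(i,j)$ and $(j,k)$ be edges involving three strands. Removing $R_{ij}$ and $R_{jk}$ from $R_{ik}$ leaves two corner rectangles. The edges are split if each corner contains an unshaded box. They are also split if translates of $R_{ij}$ and $R_{jk}$ share a box with $d=1$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) The group $W_\Pi$ is dihedral, of type $A_1\times A_1$, $A_2$ or $\tilde A_1$. So $N^\Pi$ has either one component or two components of equal dimension. Two components of dimension at least two would share an axis, contradicting tameness. All slices in the first two types are smooth, and Lemma \ref{lem:two} covers the third.

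(b) By Lemma \ref{lem:two}(b), the fixed locus belonging to two strands has dimension at most two. So its edges lead to covers of $x$ in $\tilde A_1$. These go from a dot $i$ to the first dot $j\succ i$ of the other strand.

(c) Let $(i,j)$ and $(i,k)$ be edges. If $j$ and $k$ are comparable, one of the edges leads to the top of the coset. Otherwise the top of the coset adds to $r_x$ the translates of $R_{ij}\cup R_{ik}$. These translates do not overlap, since neither $j$ nor $k$ lies northeast of $i+n$. Hence the top is at most $w$. Common targets are treated in the same way.

(d) Here $x$ is the bottom of the coset. Each element of length two adds to $r_x$ the translates of $R_{ij}$, of $R_{jk}$, and of one corner. Under either hypothesis neither element is at most $w$.
\end{proof}

\section{The Smoothness Theorem}

The main work is to rule out arrows which are not edges.

\begin{Prop}\label{prop:square}
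If $X_w$ is smooth at $x$, then no square is shaded.
\end{Prop}

\begin{proof}
Let $x$ be a counterexample which is maximal in $[e,w]$. All fixed loci of $N$ are smooth, so no two edges are split. For each edge $(i,j)$ the point $xt_{ij}$ is smooth, so it has no shaded square.

Move the origin of the plane so that $(0,0)$ is a dot and $\Sigma=R_{0,n}$ is shaded. The two facts just stated, the inequality \eqref{eq:ineq} and Lemma \ref{lem:planes}(d) are unchanged if we transpose the picture or rotate it by a half turn. Call an arrow \emph{empty} if no dot lies inside its rectangle. An empty arrow is either an edge or a square.

\smallskip
\emph{Step 1: every empty edge has an end on the strand of $0$.}

Suppose that the empty edge $(i,j)$ does not. Then $\Sigma$ is not shaded for $xt_{ij}$. So, after translating the edge, $R_{ij}\cap\Sigma$ contains a box $b$ with $d(b)=1$. Emptiness gives $i\not\prec0$ and $n\not\prec j$.

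We claim that $R_{i,n}$ is shaded. It lies in $R_{ij}\cup\Sigma$ unless either $i<0$ and $x(j)<n$, or $x(i)<0$ and $j<n$. By transposing, assume the former. Then $x(i)>0$.

Among the empty edges $(i,j')$ with $x(j')<n$, choose the one with $x(j')$ greatest. It also avoids the strand of $0$, so it meets a translate of $\Sigma$ in a box $b'$ with $d(b')=1$. Comparing rows shows that this translate is $\Sigma$ itself.

Suppose that $R_{i,n}$ contains an unshaded box, and let $c$ be a lowest one. It lies in $[i,0]\times[x(j'),n]$, so it is northwest of $b'$. In \eqref{eq:ineq} for $c$ and $b'$, the other two boxes lie in $R_{ij'}$ and $\Sigma$. Hence there is a dot $m$ between $c$ and $b'$. The rectangle $R_{im}$ is shaded by the choice of $c$.

Take $m'$ minimal with $i\prec m'\preceq m$. Then $(i,m')$ is an empty edge with $x(m')<n$ and $m'<j'$. As $R_{ij'}$ is empty, $x(m')>x(j')$. This contradicts the choice of $j'$ and proves the claim.

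By rotating, $R_{0j}$ is shaded too. Both $(i,n)$ and $(0,j)$ are thin, so they are edges. Both rectangles contain $b$, so they are split by Lemma \ref{lem:planes}(d). This is a contradiction.

\smallskip
\emph{Step 2: no other strand has a shaded square.}

Otherwise Step 1 applies to two strands, and all empty edges run between them. Every edge is a concatenation of empty arrows, so all edges run between these two strands. Then $N$ is a slice for $n=2$ with both squares shaded, contradicting Lemma \ref{lem:two}(c).

\smallskip
\emph{Step 3: the contradiction.}

Since $x\ne w$, a cover of $x$ in $[x,w]$ gives an empty edge. By Step 1 and rotation, we may take it to be $(0,j)$. Put
\[
C_1=[-n,0]\times[0,x(j)],\qquad C_2=[0,j]\times[-n,0].
\]
One square of $xt_{0j}$ is $[-n,0]\times[x(j)-n,x(j)]$. It lies in $R_{-n,0}\cup C_1$ and overlaps no translate of $R_{0j}$. It is not shaded for $xt_{0j}$, so $C_1$ contains a box which is unshaded for $x$. The same holds for $C_2$.

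Let $b_1$ be a rightmost unshaded box of $C_1$, and let $b_2$ be a highest unshaded box of $C_2$. By \eqref{eq:ineq} there are at least two dots between them. Let $m\ne0$ be one of these. Then $-n\prec m\prec j$, and $R_{mj}$ is shaded by the choice of $b_1$ and $b_2$.

Suppose $m\not\prec0$, and take $m'$ maximal with $m\preceq m'\prec j$. Then $(m',j)$ is an empty arrow avoiding the strand of $0$. This contradicts Step 1 or Step 2.

So $m\prec0$, and $(-n,m)$ is thin. The arrow $(m,j)$ is thin as well. Indeed $m+n\prec j$ would contradict the emptiness of $(0,j)$, and $m+n=j$ would contradict Step 2. The boxes $b_1,b_2$ now show that the edges $(-n,m)$ and $(m,j)$ are split, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
If $R_{ij}$ contains an unshaded box, then \eqref{eq:rank} shows that $z_{ij}$ vanishes to second order at $0\in N$. So $\dim T_0N$ is at most the number of arrows. If that number is $D$, then $N$ is smooth.

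Conversely, let $N$ be smooth. Then it is a $T$-module with finitely many stable curves, so it has exactly $D$ edges. By Proposition \ref{prop:square} every arrow is thin, and hence is an edge.
\end{proof}

\section{The Graph of an Isolated Singularity}

In this section $N$ is tame and $D\ge1$. Let $\Gamma$ be the graph whose vertices are the edges of $N$, two of them being adjacent when they are joined.

\subsection{Charts}

Fix an edge $\beta$. For each $\gamma\sim\beta$ put $\zeta_\gamma=z_\gamma$, with one exception. If $\gamma$ is the partner of $\beta$, put $\zeta_\gamma=z_{i,i+n}$, where $i$ is an end of $\beta$. Let $\Lambda(\beta)$ be the multiset of weights of the $\zeta_\gamma$. Call $\beta$ \textbf{extreme} if it is not a nonnegative combination of the other edges.

\begin{Prop}\label{prop:chart}\
\begin{enumerate}
\item[(a)] The graph $\Gamma$ is connected, and it is regular of degree $D-1$.
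\item[(b)] If $\beta\sim\gamma$, then $\Lambda(\beta)$ and $\Lambda(\gamma)$ agree modulo the span of $\beta$ and $\gamma$.
\item[(c)] If $\beta$ is extreme, then $\C[N][z_\beta^{-1}]=\C[z_\beta^{\pm1},\ \zeta_\gamma:\gamma\sim\beta]$. The functions $z_\beta$ and $\zeta_\gamma$ are algebraically independent.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $p\ne0$ lie on the axis of $\beta$, and decompose $T_pN$ under the connected kernel of $\beta$. Modulo the axis, it is the direct sum of the spaces $T_pN^\Pi$ over the planes $\Pi\ni\beta$. By Lemmas \ref{lem:two}(a) and \ref{lem:planes}(a), the differentials of $z_\beta$ and the $\zeta_\gamma$ form a basis of $T_p^*N$. This gives the degree in (a).

The fixed points of the irreducible projective $T$-variety $\operatorname{Proj}\C[N]$, graded by width, are the edges. They are connected to one another by $T$-stable curves. Each such curve is a surface in some $N^\Pi$, so its two fixed points are joined. Hence $\Gamma$ is connected.

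For (b), the subtorus fixing $N^\Pi$ acts on the tangent spaces of $N$ along the connected set $N^\Pi\setminus\{0\}$. These representations are all isomorphic.

For (c), choose a cocharacter which vanishes on $\beta$ and is positive on the other edges. It grades $\C[N][z_\beta^{-1}]$ nonnegatively. The part of degree zero is the coordinate ring $\C[z_\beta^{\pm1}]$ of the fixed locus. The $\zeta_\gamma$ generate the conormal module of this locus, so they generate the algebra by graded Nakayama. Independence follows by counting dimensions.
\end{proof}

We call the ring in (c) the \textbf{chart} at $\beta$. We will identify slices by the following consequence of \eqref{eq:finite}. \emph{A normal subring of $\C[N]$ which contains the edge coordinates and has the same fraction field is all of $\C[N]$.}

\begin{Prop}\label{prop:complete}
If $\Gamma$ is complete, then $N$ is smooth or is a Kleinian surface.
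\end{Prop}

\begin{proof}
There are $D$ edges, so their coordinates generate a polynomial ring $P$. If there are no partners, a chart shows that $P$ has the same fraction field as $\C[N]$. Then $\C[N]=P$.

Suppose that $\beta,\beta^*$ are partners and that $\eta$ is a third edge. We have $\beta+\beta^*=k\delta$ with $k\ge2$. If $\eta$ had no partner, Proposition \ref{prop:chart}(b) would give $\beta^*\equiv\delta$ modulo $\beta$ and $\eta$. But $\delta$ is not in the span of $\beta$ and $\eta$. So every edge has a partner, and we may assume that $\beta$ is extreme.

Let $i$ be an end of $\eta$ lying on neither strand of $\beta$, and put $h=z_{i,i+n}$. In the chart at $\beta$, the only monomial of weight $\delta$ involving $\zeta_{\beta^*}$ is $\zeta_{\beta^*}$ itself. It does not occur in $h$, because $h$ vanishes on the surface belonging to $\beta,\beta^*$. So $h$ lies in the fraction field of $P$. It is integral over $P$, so $h\in P$.

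On the surface belonging to $\eta,\eta^*$, this makes $h$ a polynomial in $z_\eta,z_{\eta^*}$. But a proper power of $h$ equals $\pm z_\eta z_{\eta^*}$ there, which is impossible.
\end{proof}

\subsection{Rank Three}

From now on we write $(s,t)$ for the edge from the strand $s$ to the strand $t$, as Lemma \ref{lem:planes}(b) allows.

\begin{Def}
A \textbf{diamond} $(s;m,m';t)$, with $m\ne m'$, consists of edges $(s,m)$, $(s,m')$, $(m,t)$, $(m',t)$ such that $(s,m)+(m,t)=(s,m')+(m',t)$ and
\[
(s,m)\sim(m',t),\quad (s,m')\sim(m,t),\quad (s,m)\not\sim(m,t),\quad (s,m')\not\sim(m',t).
\]
We allow $s=t$. The first two pairs displayed are called \textbf{opposite}.
\end{Def}

On three strands there are six possible edges. We index them cyclically:
\[
e_1=(1,2),\ e_2=(1,3),\ e_3=(2,3),\ e_4=(2,1),\ e_5=(3,1),\ e_6=(3,2).
\]
Each runs from a dot to the first dot northeast of it on the other strand. So there are integers $\Delta_i\ge0$ and $c_i\ge1$ with
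\[
e_{i-1}+e_{i+1}=e_i+\Delta_i\delta,\qquad e_i+e_{i+3}=c_i\delta,\qquad c_i=\Delta_{i+1}+\Delta_{i+2}=\Delta_{i-1}+\Delta_{i-2}.
\]

\begin{Prop}\label{prop:three}
Let $\beta\sim\eta\sim\gamma$, where $\beta$ and $\gamma$ are split or are partners. Let $U$ be the span of the three edges, and let $Y$ be the component of $N^U$ containing the axis of $\eta$. Up to dihedral symmetry of the indices of the $e_i$, the edges of $Y$ form one of the following \textbf{pieces}.
\begin{enumerate}
\item[(P1)] The edges $(s,t),(s,t'),(s',t),(s',t')$ on four strands, with $(s,t)+(s',t')=(s,t')+(s',t)$.
\item[(P2)] A diamond.
\item[(P3)] The edges $e_1,\dots,e_4$, with $e_1,e_4$ partners and $\Delta_2=\Delta_3=1$.
\item[(P4)] All six $e_i$, with $e_1,e_4$ partners, the other four forming a diamond, and $\Delta_2=\Delta_3=\Delta_5=\Delta_6=1$.
\item[(P5)] All six $e_i$, with $e_i,e_{i+3}$ partners and $\Delta_i=1$ for every $i$.
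\end{enumerate}
In each piece, the joined pairs are those with a common source or target, the stated partners, and the opposite pairs of the stated diamond.
\end{Prop}

\begin{proof}
The space $U$ has dimension three. The components of $N^U$ meet only at $0$. So $Y$ is a tame slice for $W_U$, and its graph is the connected component of $\eta$ in $\Gamma\cap U$. It is singular and has dimension at least three. By Proposition \ref{prop:complete} its graph is not complete.

A singular product of two positive-dimensional varieties is not tame. Hence $W_U$ is irreducible, of type $A_3$ or $\tilde A_2$. In type $A_3$ the only maximal singular points are $2143<4231$ and $1324<3412$. These give (P1) and (P2).

Now let $n=3$ and $N=Y$. Consecutive edges $e_i,e_{i+1}$ are joined by Lemma \ref{lem:planes}(c). ``Along $e_ie_j$'' will mean that we apply Proposition \ref{prop:chart}(b) to this pair. Modulo $e_i$ and $e_{i+1}$ we have
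\[
e_{i-1}\equiv\Delta_i\delta,\qquad e_{i+2}\equiv\Delta_{i+1}\delta,\qquad e_{i+3}\equiv c_i\delta,\qquad e_{i+4}\equiv c_{i+1}\delta.
\]
A connected, regular, noncomplete graph on at most five vertices is a cycle of length four or five. So with at most five edges there are four cases.

\emph{Edges $e_1,\dots,e_5$.} Along $e_1e_2$, $e_2e_3$ and $e_3e_4$ we get $c_2=\Delta_2=\Delta_3=\Delta_4$. This contradicts $c_2=\Delta_3+\Delta_4\ge1$.

\emph{Edges $e_1,e_3,e_4,e_5$.} Along $e_3e_4$ we get $\Delta_4=c_1\ge1$. Along $e_1e_3$ we get $e_5\equiv e_4$, that is, $\Delta_4=0$. This is a contradiction.

\emph{Edges $e_1,e_2,e_4,e_5$.} If $e_1\sim e_4$, then $e_2\equiv e_5\equiv-e_2$ modulo $e_1$ and $\delta$, which is false. So the cycle is $e_1e_2e_4e_5$. Along $e_1e_2$ we get $c_1=c_2$. This is (P2).

\emph{Edges $e_1,\dots,e_4$.} Along $e_2e_3$ we get $\Delta_2=\Delta_3$, so $c_1\ne\Delta_2$. Along $e_1e_2$ it then follows that $e_1,e_4$ are partners and $\Delta_2=1$. This is (P3).

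Suppose now that all six edges occur. Let $r$ be a right descent of $w$. Then $xr$ is also a singular point, so $xr<x$. Let $r,r'$ be the Coxeter generators of the group $\tilde A_1$ on the two strands moved by $r$. Both edges between these strands occur, so $xr'\le w$, and therefore $xr'r\le w$. By Lemma \ref{lem:two} these two edges are partners. Call them $e_1,e_4$. The degree of $\Gamma$ is three or four, which leaves three cases.

\emph{Degree four.} The split pairs form a perfect matching. By symmetry it is $e_1e_3$, $e_2e_5$, $e_4e_6$. Along $e_1e_4$ we get $e_3\equiv e_6\equiv-e_3$, which is false.

\emph{Degree three, with $e_2\sim e_6$ and $e_3\sim e_5$.} Along $e_1e_2$ we get $\Delta_2=1$. In the same way $\Delta_3=\Delta_5=\Delta_6=1$. Hence $c_2=c_3$, and we have (P4).

\emph{Degree three, with $e_i\sim e_{i+3}$ for all $i$.} The pairs $e_{i-1},e_{i+1}$ are split, so their planes contain no third edge and every $\Delta_i\ge1$. Thus $c_2=\Delta_6+\Delta_1$ exceeds both $1$ and $\Delta_1$. Along $e_1e_2$ we conclude that $e_2,e_5$ are partners and $\Delta_2=\Delta_1$. Continuing around the hexagon, all three pairs are partners and all $\Delta_i$ are equal. Two of the thin edges $e_1,e_3,e_5$ both have width less than $n$, or both have height less than $n$. The width or height of their sum is then less than $2n$, so some $\Delta_i\le1$. This is (P5).
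\end{proof}

\begin{Prop}\label{prop:rules}
Suppose that $\Gamma$ is not complete.
\begin{enumerate}
\item[(R1)] Partners have sum $2\delta$ and have no common neighbor. If $\beta$ has a partner, then every other neighbor of $\beta$ shares its source or its target.
\item[(R2)] Let $\beta\not\sim\gamma$, and let $\eta$ be a common neighbor which is the partner of neither. Put $\eta'=\beta+\gamma-\eta$. Then one of two things happens. Either $\eta'$ is another such common neighbor and $\eta'\not\sim\eta$, or $\eta'=\delta$ and one of $\beta,\gamma$ has a partner.
\item[(R3)] Every joined pair lies in a piece. In particular, two joined edges share a source, share a target, are partners, or are opposite in a diamond.
\end{enumerate}
\end{Prop}

\begin{proof}
The graph $\Gamma$ has degree at least two. So (R1) and (R2) can be read off from the list of pieces. The list also shows that a split pair at distance two has a common neighbor of the kind in (R2).

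For (R3), let $\beta_1\sim\beta_2$. If some third edge is joined to exactly one of them, then Proposition \ref{prop:three} applies. Suppose there is no such edge. By (R1), neither $\beta_i$ has a partner. Choose $\gamma$ at distance two from $\beta_1$, and hence from $\beta_2$.

Let $K$ be the set of common neighbors of $\beta_i$ and $\gamma$, other than the partner of $\gamma$. It is nonempty and does not depend on $i$. By (R2), each involution $\rho_i(\eta)=\beta_i+\gamma-\eta$ maps $K$ into $K\cup\{\delta\}$ without fixed points. Join each $\eta\in K$ to $\rho_1(\eta)$ and $\rho_2(\eta)$. In the resulting finite graph only $\delta$ can have degree less than two, so there is a cycle along which $\rho_1$ and $\rho_2$ alternate. This is impossible, because $\rho_1\rho_2$ is a nonzero translation.
\end{proof}

We will often use only the following consequence of (R2). For $\beta,\gamma,\eta$ as there,
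\begin{equation}\label{eq:test}
\beta+\gamma-\eta\text{ is congruent modulo $\delta$ to $0$ or to some }\ep_a-\ep_b.
\end{equation}

\section{Proof of Main Theorem}

Let $x$ be a maximal singular point. If $\Gamma$ is complete, then $N$ is of type (1) by Proposition \ref{prop:complete}. So we assume that it is not.

\subsection{Slices without Diamonds}\label{sub:nodiamond}

Suppose there is no diamond. Let $A$ and $B$ be the sets of strands occurring as sources and as targets of edges. Put $a=|A|$, $b=|B|$ and $L=A\cap B$. The edges form a bipartite graph $G$ on the disjoint union of $A$ and $B$. In (P3) and (P5), partners are linked by a chain of common sources and targets. So $G$ is connected, by (R3). Also $a,b\ge2$, since $\Gamma$ is not complete.

Take a path $(s,t'),(s,t),(s',t)$ in $G$. Its outer edges are split by (R3). By (R2),
\begin{equation}\label{eq:additive}
(s,t')+(s',t)-(s,t)=\begin{cases}\text{the edge }(s',t')&\text{if }s'\ne t',\\ \delta&\text{if }s'=t'.\end{cases}
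\end{equation}
So a source and a target at distance three in $G$ are the same strand. A shortest path of length five would then consist of five edges on three strands, with the sixth edge missing. No piece has this form. Hence $(s,t)$ is an edge for all distinct $s\in A$ and $t\in B$.

Let $s,s'\in L$ be distinct. Since $G$ is connected, there is a third source or target. Together with it, $(s,s')$ and $(s',s)$ lie in a piece (P3) or (P5). So they are partners, with sum $2\delta$.

It follows that $(s,t)$ has degree $a+b-3$ in $\Gamma$ if $s$ or $t$ is in $L$, and degree $a+b-2$ otherwise. By regularity there are two possibilities:
\[
L=\emptyset\text{ and }D=a+b-1,\qquad\text{or}\qquad L\in\{A,B\}\text{ and }D=a+b-2.
\]
In the second case $\max(a,b)\ge3$.

By \eqref{eq:additive} and the value $2\delta$ just found, we can represent $A$ and $B$ by sets of dots $A_0$ and $B_0$ so that the pairs in $A_0\times B_0$ are exactly the edges and the squares of the strands in $L$. All these pairs are arrows, by Lemma \ref{lem:two}(a). Put $A_j=A_0+jn$ and $B_j=B_0+jn$.

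Let $V$ be the set of matrices $Z$ whose off-diagonal entries are $z_{st}=p_sq_t$ for $(s,t)\in A_j\times B_j$ and zero elsewhere. Here $p_s$ and $q_t$ depend only on the strand, and $\sum_{k\in L}p_kq_k=0$. Such a matrix has determinant $1$. The variety $V$ is of type (2) or (4) and has dimension $D$. So it suffices to show that $V\subset N$.

Fix a box $c$ for which $Z^c\ne0$. Let $j$ be greatest such that $A_j$ has a dot southwest of $c$. Let $l$ be least such that $B_l$ has a dot northeast of $c$. Then $j\le l$, because $s+n\prec t$ holds for no pair in $A_0\times B_0$. Let $\pi_i$ be the sum of $p_kq_k$ over the dots $k\in B_{i-1}\cap A_i$ northwest of $c$. For $s\in A_{j'}$ and $t\in B_{l'}$, formula \eqref{eq:rank} gives
\[
Z^c_{st}=p_sq_t\prod_{j'<i\le l'}(-\pi_i).
\]
Splitting the product at $j$ shows that $Z^c$ has rank at most one.

It remains to see that $c$ is shaded. If $j=l$, then $c$ lies in the rectangle of an arrow. If $j<l$, then $\pi_{j+1}$ is a factor of every entry, so it is nonzero. Each dot of $B_j\cap A_{j+1}$ is northwest or southeast of $c$. Both positions occur, since the sum over all of $L$ is zero. Thus $c$ is shaded by Lemma \ref{lem:two}(a). We conclude that $N=V$.

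\subsection{The Shape of a Slice with a Diamond}

Write $\Out(s)$ for the set of targets of edges leaving $s$, and define $\In(t)$ similarly. The rules (R1)--(R3) are unchanged when all edges are reversed. So each statement below has a \emph{dual}, which we use freely.

\begin{Lem}\label{lem:diamond}
Let $(s;m,m';t)$ be a diamond and put $M=\Out(s)$.
\begin{enumerate}
\item[(a)] No edge of a diamond has a partner.
\item[(b)] We have $M=\In(t)$, so $s,t\notin M$. Any two distinct elements of $M$ form a diamond with $s$ and $t$.
\item[(c)] An edge between two strands of $M$ has a partner.
\end{enumerate}
Now let $m,m'\in M$ be arbitrary, and let $(\sigma,m)$ be an edge with $\sigma\ne s$.
\begin{enumerate}
\item[(d)] If $m'\ne m$, then $(\sigma,m)\not\sim(s,m')$. Moreover $(\sigma,m)+(s,m')-(s,m)$ is the edge $(\sigma,m')$ if $\sigma\ne m'$, and is $\delta$ if $\sigma=m'$.
\item[(e)] If $m'\ne m$, then $(\sigma,m)\sim(m',t)$, unless $\sigma=t$ and $(m';t,s;m)$ is a diamond.
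\item[(f)] If $M\ne\{m,m'\}$, then $(\sigma,m)\not\sim(m',t)$. This includes the case $m=m'$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Opposite edges share neither source nor target and are not partners. Apply (R1).

(b) Let $u\in M\setminus\{m,m'\}$. The edges $(s,u)$ and $(m',t)$ have the common neighbor $(s,m)$, and $\ep_m+\ep_{m'}-\ep_u-\ep_t$ violates \eqref{eq:test}. So they are joined. Now apply (R2) and (a) to the split pair $(s,m'),(m',t)$ with $\eta=(s,u)$. This shows that $(s;m',u;t)$ is a diamond. Repeating the argument and its dual proves (b).

(c) Suppose $(m,m')$ is an edge. It has the neighbor $(s,m')$ in common with $(s,m)$. If $(m,m')\not\sim(s,m)$, we are in the second case of (R2), and we are done by (a).

Otherwise (R3) shows that $(m;m',s;m)$ is a diamond. Its piece also contains $(s,m')$, so that piece is (P4). Then $(s,m')$ has a partner, contradicting (a).

(d) If the two edges were joined, then by (R3) and (a) either $(\sigma;m,s;m')$ or $(s;m',\sigma;m)$ would be a diamond. The edge $(s,m)$ contradicts (c) and (a) in the first case, and (b) in the second. So the edges are split, and the rest is (R2).

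(e) If the edges are split, apply \eqref{eq:test} with $\eta=(s,m)$. The weight $\ep_\sigma+\ep_{m'}-\ep_s-\ep_t$ forces $\sigma=t$. Then (R2) gives the stated diamond.

(f) Take $m''\in M\setminus\{m,m'\}$. The pair $(\sigma,m),(s,m'')$ is split by (d), and $(m',t)\sim(s,m'')$. If also $(m',t)\sim(\sigma,m)$, then $\ep_\sigma+\ep_s+\ep_t-\ep_m-\ep_{m'}-\ep_{m''}$ would violate \eqref{eq:test}.
\end{proof}

We call $M$ the \textbf{middle} of the diamond. When $M=\{m_1,m_2\}$, put $A=\In(m_1)\setminus M$ and $B=\Out(m_1)\setminus M$. By (c), (d) and its dual, the edges meeting $M$ can be arranged in two rows, with $\sigma\in A$ and $\tau\in B$:
\begin{equation}\label{eq:rows}
\begin{array}{lll}
a_\sigma=(\sigma,m_1),&\quad b_\tau=(m_2,\tau),&\quad c=(m_2,m_1),\\
a'_\sigma=(\sigma,m_2),&\quad b'_\tau=(m_1,\tau),&\quad c'=(m_1,m_2).
\end{array}
\end{equation}
The last column may be absent. If it is present, it consists of partners. Also by (d) and its dual, there is a weight $\mu$ with
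\[
a'_\sigma=a_\sigma+\mu,\qquad b'_\tau=b_\tau+\mu,\qquad c=\delta-\mu,\qquad c'=\delta+\mu.
\]
The two edges of each column are joined.

\begin{Prop}\label{prop:shapes}
If there is a diamond, then one of the following holds.
\begin{enumerate}
\item[(i)] The edges are $(s,m)$ and $(m,t)$ for $m\in M$, where $|M|=k\ge3$. The split pairs are exactly $(s,m),(m,t)$.
\item[(ii)] The edges are those in \eqref{eq:rows}, without the last column, and $A=B$ has $k\ge2$ elements. The sum $a_\sigma+b_\sigma$ is independent of $\sigma$. Two edges are joined exactly when they share a row or a column, except that $a_\sigma\not\sim b_\sigma$ and $a'_\sigma\not\sim b'_\sigma$.
\item[(iii)] The edges are those in \eqref{eq:rows}, and two of them are joined exactly when they share a row or a column.
\end{enumerate}
\end{Prop}

\begin{proof}
The letters (a)--(f) refer to Lemma \ref{lem:diamond}.

Suppose first that every middle has at least three elements. If $(\sigma,m)$ is an edge with $\sigma\ne s$, then (e) and (f) show that $\sigma=t$ and that some diamond has middle $\In(m)=\{s,t\}$. This is excluded. So $\In(m)=\{s\}$, and dually $\Out(m)=\{t\}$. By (R3), the edges in (i) are joined to no others. As $\Gamma$ is connected, (i) holds.

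Now let $(s;m_1,m_2;t)$ have middle $M=\{m_1,m_2\}$. We claim that \emph{every neighbor $\gamma$ of $a_s$ is $a'_s$ or lies in the first row}.

By (R3), the only case needing an argument is that of $\gamma=(u,v)$ in a diamond $(u;s,v;m_1)$. Here $v\in A$, by (a) and (c). If $u=m_2$, then $\gamma=b_v$. The case $u=m_1$ is excluded by the dual of (f) when $v\ne t$, and by the original diamond when $v=t$.

Suppose $u\notin M$. Then $\gamma\sim b_t$, because $\gamma+b_t-a_s$ violates \eqref{eq:test}. We have $u,v\notin\In(t)$, so (R3) leaves only the possibility that $(m_2;t,u;v)$ is a diamond. Thus $(t,v)$ is an edge which is split from $b_t$. By (e), applied to $(u;s,v;m_1)$, it is joined to $a_s$. But
\[
b_t+(t,v)-a_s\equiv\ep_{m_1}+\ep_{m_2}-\ep_s-\ep_v
\]
violates \eqref{eq:test}. This proves the claim.

Suppose that no diamond begins at one $m_i$ and ends at the other. By (d), (e), (f) and their duals, every $(\sigma;m_1,m_2;\tau)$ is a diamond. So any two edges in a row of \eqref{eq:rows} are joined. By the claim and the regularity of $\Gamma$, these edges have no neighbors outside their row and column. Connectedness gives (iii).

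Otherwise, say a diamond begins at $m_2$ and ends at $m_1$. By (b), the last column is absent, $A=B$, and $(m_2;\sigma,\tau;m_1)$ is a diamond for all $\sigma\ne\tau$. So the first row is as described in (ii). By the claim, $\Gamma$ has degree $2k-1$, and the first row has no further neighbors. For $\sigma\ne\tau$, apply (R2) to the split pair $a_\sigma,b'_\tau$ with $\eta=b_\tau$. It gives $a'_\sigma\sim b'_\tau$. Now every edge in \eqref{eq:rows} has $2k-1$ neighbors there, and (ii) follows.
\end{proof}

\subsection{Identifying the Slice}

We take the three cases of Proposition \ref{prop:shapes} in turn.

\smallskip
\emph{Case (i).} Write $a_m=(s,m)$, $b_m=(m,t)$ and $\kappa=a_m+b_m$. The $a_m$ and $\kappa$ are linearly independent, so every edge is extreme. In the chart at $a_m$, the monomials of weight $b_m$ are $z_{a_l}z_{b_l}/z_{a_m}$ for $l\ne m$. Hence there is a relation
\begin{equation}\label{eq:quadric}
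\sum_l\lambda_l\,z_{a_l}z_{b_l}=0
\end{equation}
with $\lambda_m\ne0$. It has at least two terms, so it is irreducible.

The $2k$ coordinates generate a field of transcendence degree $2k-1$. So this relation is unique up to a scalar. As $m$ was arbitrary, every $\lambda_l$ is nonzero. The edge coordinates therefore generate the coordinate ring of a nondegenerate quadric cone. This ring is normal and has the same fraction field as $\C[N]$. So $N$ is of type (3).

\smallskip
\emph{Case (ii).} Put $\kappa=a_\sigma+b_\sigma$. Then $\kappa+\mu$ is a positive multiple of $\delta$. So the $a_\sigma$, $\kappa$ and $\mu$ are linearly independent, and again every edge is extreme.

The chart at $a_s$ has coordinates $z_{a_s}^{\pm1}$, $u=z_{a'_s}/z_{a_s}$, and $z_{a_\sigma},z_{b_\sigma}$ for $\sigma\ne s$. As in case (i), the first row satisfies a nondegenerate relation \eqref{eq:quadric}. For each $\gamma\ne b_s$ in the first row, the only monomial of weight $\gamma'=\gamma+\mu$ is $uz_\gamma$. So $z_{\gamma'}$ is a nonzero multiple of $uz_\gamma$. The chart at another $a_\sigma$ gives the same conclusion for $\gamma=b_s$.

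Thus the edge coordinates generate the coordinate ring of the cone over $\PP^1\times Q^{2k-2}$. This ring is normal, so $N$ is of type (5).

\smallskip
\emph{Case (iii).} Here the weights may satisfy further linear relations, so we argue differently.

Represent $a_\sigma$ and $a'_\sigma$ by pairs of dots $(\sigma,m_1)$ and $(\sigma,m_2)$. The dots $m_1,m_2$ are incomparable. Otherwise they would give an edge of weight $\pm\mu$, whereas an edge between their strands has weight $\delta\pm\mu$.

It follows that $a_\sigma$ is extreme. Indeed, an expression for it as a nonnegative combination of other edges would be a unit flow from $\sigma$ to $m_1$. Such a flow decomposes into paths and cycles. Each path begins with $a'_\sigma$, so by incomparability its weight exceeds $a_\sigma$ by a positive multiple of $\delta$. The weight of each cycle is also a positive multiple of $\delta$. So the total would exceed $a_\sigma$. Dually, every $b_\tau$ is extreme.

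Let $P$ be the polynomial ring generated by the coordinates in the first row. For $\gamma\in\{a_\sigma,b_\tau\}$ put $u_\gamma=z_{\gamma'}/z_\gamma$. The chart at $\gamma$ is $P[z_\gamma^{-1}][u_\gamma]$. For a weight $\nu$, let $\phi(\nu)$ be the coefficient of the strand $m_2$ minus that of the strand $m_1$. Then
\[
\phi(a_\sigma)=\phi(b_\tau)=1,\qquad\phi(c)=2,\qquad\phi(\mu)=-2.
\]

Let $\eta\ne\gamma$ be another edge in $\{a_\sigma,b_\tau\}$. Then $u_\gamma$ and $u_\eta$ generate the same polynomial ring over $P[z_\gamma^{-1},z_\eta^{-1}]$. So $u_\eta=\lambda u_\gamma+f$, with $\lambda$ a unit and $f$ an element of this coefficient ring. The unit $\lambda$ has weight zero, so it is a constant.

The two charts give $z_\eta f\in P[z_\gamma^{-1}]$ and $z_\gamma f\in P[z_\eta^{-1}]$. Hence $z_\gamma z_\eta f\in P$. Its weight $\gamma+\eta'$ is nonzero and has $\phi=0$, which forces $f=0$. So after rescaling, all the $u_\gamma$ equal a single function $u$. Intersecting the two charts gives $\C[N]\subset P[u]$.

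If the last column is absent, the edge coordinates are the $z_\gamma$ and $uz_\gamma$. They generate the normal ring of rank one matrices with two rows, and $N$ is of type (2).

Suppose the last column is present. Let $h$ be the function of weight $\delta$ attached to the partners $c,c'$. Since $m_1,m_2$ are incomparable, some positive combination $\psi$ of width and height vanishes on $\mu$. Then $\psi(c)=\psi(\delta)=\psi(c')$.

Expand $h$ and $z_{c'}$ in monomials $u^e\omega$, with $\omega$ a monomial of $P$. If $z_c$ divides $\omega$, then $\psi$ shows that $\omega=z_c$. In that case $e=1$ for $h$ and $e=2$ for $z_{c'}$. Otherwise $\phi$ shows that $\omega$ has degree $2e$ or $2e-2$. This degree is positive, hence at least $e$. So $u^e\omega$ is a product of edge coordinates from the other columns, and it vanishes on the Kleinian surface belonging to $c,c'$.

Neither $h$ nor $z_{c'}$ vanishes on that surface. Therefore $uz_c$ and $u^2z_c$ occur with nonzero coefficients, and both lie in $\C[N]$. The entries of
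\[
\begin{pmatrix}\cdots&z_\gamma&\cdots&z_c&uz_c\\ \cdots&uz_\gamma&\cdots&uz_c&u^2z_c\end{pmatrix}
\]
generate a subring of $\C[N]$ containing all the edge coordinates. It is the normal ring of the cone over a rational normal scroll, so it equals $\C[N]$. Thus $N$ is of type (4) with $a=2$.

\subsection{Existence}\label{sub:exist}

Type (1) occurs by Lemma \ref{lem:two}. Types (2) and (3) occur already in $S_n\subset W$ \cite{Co,Ma2}. For the other two types we use the familiar realization of nilpotent matrices and circular complexes in the affine flag variety; compare \cite{Mag}.

Divide $\Z$ periodically into consecutive blocks, and let $x$ reverse each block. Then $Z$ is block upper unitriangular, with blocks $Z_{[i,j]}$. Let $p_i$ be the last integer of block $i$. Impose $Z^c=0$ at the boxes $c=(p_i,p_{i+1})$ and $c=(p_{i+1},p_i)$, and $\rank Z^c\le1$ at $c=(p_i,p_i)$. By \eqref{eq:rank}, these conditions say that
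\[
Z_{[i,j]}=0\ \ (j\ge i+2),\qquad Z_{[i,i+1]}Z_{[i+1,i+2]}=0,\qquad\rank Z_{[i,i+1]}\le1.
\]

For $n=k+2$, with blocks of sizes $2$ and $k$ alternating, this is the variety (5).

For $n=b$, with one block per period, it is the variety of traceless $b\times b$ matrices of rank at most one. If $a<b$, we also impose $Z^c=0$ at $c=(p_i-a,p_i)$. This kills the first $b-a$ rows, and we obtain the variety (4).

A locus defined by rank conditions is a union of slices $N_{x,w}$. Ours are irreducible, so each is a single slice. Each has an isolated singularity, so $x$ is a maximal singular point. This completes the proof of Theorem \ref{thm:main}. \qed

\section{The Singular Locus}

\begin{proof}[Proof of Theorem \ref{thm:locus}]
For $k\ge1$, regard $x$ and $w$ as affine permutations of period $kn$, and let $X^{(k)}_w$ be the corresponding Schubert variety. Lengths and numbers of arrows are both multiplied by $k$. By Theorem \ref{thm:smooth}, $X_w$ is singular at $x$ if and only if $X^{(k)}_w$ is.

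Suppose that $r_x\le r_{w[v]}$, with $I$ and $v$ as in the statement. The function $r_w-r_{w[v]}$ is nonnegative and has finite support. Choose $k$ so large that $|I|\le kn$ and the shifts of this support by multiples of $(kn,kn)$ are disjoint. Rearranging $w$ on every interval $I+jkn$ gives an element $y$ of period $kn$ with $x\le y\le w$. The interval $[y,w]$ lies in a coset of the standard parabolic subgroup permuting $I$. So its slice is $N_{v,w_I}$, which is singular. Hence $X^{(k)}_w$ is singular at $y$, and therefore at $x$.

Conversely, suppose that $X_w$ is singular at $x$. The shaded boxes lie in a strip around the diagonal, so every shaded rectangle has width at most some constant $C$. Take $kn>2C$, and let $y\ge x$ be a maximal singular point of $X^{(k)}_w$. Since $r_w-r_y\le d$, the edges at $y$ have width at most $C$.

No two strands carry edges in both directions, since their widths would add up to at least $kn$. This excludes type (1). It also excludes $L\ne\emptyset$ in Subsection \ref{sub:nodiamond}. In Proposition \ref{prop:shapes} it excludes case (ii), the last column of \eqref{eq:rows}, and any coincidence of a source strand with a target strand outside $M$.

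In each remaining case, the additivity of the weights lets us represent all the edges using one dot from each strand involved. These dots lie in an interval $I$ of at most $2C+1$ integers. So all edges lie in the span of the roots of the parabolic subgroup permuting $I$, and $w$ is in the same coset of this subgroup as $y$. The pattern $v$ of $y$ on $I$ is then a maximal singular point of $X_{w_I}$, and $r_x\le r_y\le r_{w[v]}$.
\end{proof}

\end{document}
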